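\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{stheorem}{Theorem}
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hypothesis}{LDC hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fd}{\widehat{\F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Check}{\mathsf{Check}}
\newcommand{\Walk}{\mathsf{Walk}}
\newcommand{\vin}{v_{\rm in}}
\newcommand{\vout}{v_{\rm out}}

\title{Relaxed Locally Correctable Codes with Sharp Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A relaxed locally correctable code (RLCC) allows any symbol of a corrupted codeword to be recovered from a few queries, with the option of aborting when corruption is noticed. Asadi and Shinkar constructed $q$-query RLCCs that encode $K$ bits in $K^{1+O(1/q)}$ symbols, and lower bounds of the form $K^{1+\Omega(1/q)}$ have since been proved. This work concerns the constant in the exponent.

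Over an alphabet of constant size, we construct $q$-query RLCCs with any soundness $\sigma<1$ and length $K^{1+2\sigma/(q-9)}$. We also construct relaxed locally \emph{decodable} codes (RLDCs) with arbitrarily small error and length $K^{1+1/(\lceil q/2\rceil-1)+o(1)}$, for every $q\ge3$. We prove that the constant $2\sigma$ and the latter exponent are both optimal, unless there are constant-query locally decodable codes of polynomial length.

For symbols of $K^{o(1)}$ bits and non-adaptive decoders we obtain exact answers with no hypothesis. As the error tends to zero, the optimal exponent is $1+\frac1{q-2}$ for RLCCs and $1+\frac1{q-1}$ for RLDCs.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{locally decodable code (LDC)} allows each bit of the message to be recovered by reading a few symbols of a noisy codeword. With a constant number of queries, all known LDCs have superpolynomial length~\cite{Yek08,Efr12}. Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan~\cite{BGHSV06} showed that nearly linear length is possible if the decoder may abort. Gur, Ramnarayan and Rothblum~\cite{GRR18} asked for the same guarantee for every symbol of the codeword. A code $C\colon\{0,1\}^K\to\Sigma^N$ is a \emph{relaxed locally correctable code (RLCC)} with radius $\delta$ and soundness $\sigma$ if an algorithm that gets an index $i$ and makes $q$ queries to a word $w$ can meet two requirements.
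\begin{description}
\item[Completeness:] On a codeword $c$, the output is always $c_i$.
\item[Soundness:] On a word $\delta$-close to a codeword $c$, the output is $c_i$ or the abort symbol $\bot$ with probability at least $\sigma$.
\end{description}
We call $1-\sigma$ the \emph{error}. A \emph{relaxed locally decodable code (RLDC)} has the same guarantees for the message bits.

The main theorem of Asadi and Shinkar~\cite{AS21} gives, for constant $q$, RLCCs with $O(q)$ queries and length $K^{1+O(1/q)}$. Goldberg, Gur and Saraogi~\cite{GGS25,GGS26} proved lower bounds of the form $K^{1+\Omega(1/q)}$. The unspecified constants sit in the exponent, so a polynomial gap remains, and the question about the optimal trade-off raised in~\cite{AS21} now takes the following form.

\begin{center}
\fbox{What is the exact exponent of the shortest $q$-query RLCC or RLDC?}
\end{center}

Our main construction spends two queries on each unit of the denominator of the exponent.

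\begin{stheorem}[Main Theorem]\label{thm:main}
For every integer $L\ge1$ and every $\eps\in(0,1)$ there is a finite alphabet $\Sigma$ and an explicit family of codes $C\colon\{0,1\}^K\to\Sigma^N$ with relative distance at least $1/3$ and
\[
N=K^{1+1/L+o(1)},
\]
such that $C$ is an RLCC with $2L+4$ queries and an RLDC with $2L+1$ queries. Both algorithms are non-adaptive, with radius $\eps/4$ and error at most $\eps$.
\end{stheorem}

\begin{scorollary}\label{cor:sigma}
For every $q\ge10$ and $\sigma\in(0,1)$ there is a family of $q$-query RLCCs with soundness $\sigma$ and length $N\le K^{1+2\sigma/(q-9)}$, whose alphabet and radius depend only on $q$ and $\sigma$.
\end{scorollary}

A $q$-query LDC over a constant alphabet has length at least $K^{1+2/(q-2)-o(1)}$~\cite{KdW04,AGKM23,JM25,BHKL25}. Thus Theorem~\ref{thm:main} gives RLDCs polynomially shorter than any LDC for every odd $q\ge3$, which was known for $q=3$~\cite{GMWZ25}. At the usual soundness $2/3$, Corollary~\ref{cor:sigma} gives such a separation for every $q\ge24$, even for RLCCs.

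Next we show that a substantial improvement of these exponents would refute the following statement, whose truth is a long-standing open problem.

\begin{hypothesis}
There is no infinite family of binary LDCs of polynomial length with constant query complexity, constant radius, and success probability $1/2+\Omega(1)$.
\end{hypothesis}

\begin{stheorem}\label{thm:cond}
Assume the LDC hypothesis. Consider a family of $q$-query RLDCs or RLCCs over a fixed alphabet, with constant radius and soundness $\sigma$. The codes may be nonlinear and the decoders adaptive.
\begin{enumerate}[label=(\alph*)]
\item The length satisfies $N\ge K^{1+2\sigma/q-o(1)}$.
\item If $q\ge3$ and the error is less than $1/(\lceil q/2\rceil+1)$, then $N\ge K^{1+1/(\lceil q/2\rceil-1)-o(1)}$.
\end{enumerate}
\end{stheorem}

Part (a) matches Corollary~\ref{cor:sigma} up to an additive constant in $q$. Part (b) matches the RLDC of Theorem~\ref{thm:main} for every $q\ge3$. For somewhat larger symbols we need no hypothesis, and we obtain the exact exponent for RLCCs as well.

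\begin{stheorem}\label{thm:large}
Fix $q\ge3$, and consider families of codes with symbols of $K^{o(1)}$ bits, constant radius, and non-adaptive $q$-query decoders.
\begin{enumerate}[label=(\alph*)]
\item For every $\eps>0$ there are RLCCs of length $K^{1+1/(q-2)+o(1)}$ and RLDCs of length $K^{1+1/(q-1)+o(1)}$ with error at most $\eps$.
\item RLDCs and RLCCs with soundness $\sigma$ satisfy $N\ge K^{1+\sigma/(q-\sigma)-o(1)}$.
\item For every $\zeta>0$ there is an $\eps>0$ such that RLCCs with error at most $\eps$ satisfy $N\ge K^{1+1/(q-2)-\zeta}$ for all large $K$.
\end{enumerate}
\end{stheorem}

Writing $N=K^{1+a}$, the table shows the value of $a$ in the limit of small error.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
 & \multicolumn{2}{c|}{constant alphabet} & $K^{o(1)}$-bit symbols\\
 & construction & conditional lower bound & exact (non-adaptive)\\\hline
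RLDC & $1/(\lceil q/2\rceil-1)$ & $1/(\lceil q/2\rceil-1)$ & $1/(q-1)$\\
RLCC & $1/(\lfloor q/2\rfloor-2)$, for $q\ge6$ & $1/(\lceil q/2\rceil-1)$ & $1/(q-2)$
\end{tabular}
\end{center}

\begin{remark}
The alphabet in Theorem~\ref{thm:main} does not grow with $K$, but it is not binary. The codes of~\cite{AS21} are built over a field of size $K^{\Theta(1/q)}$ and made binary at a constant-factor cost in queries. We do not determine the best constant for binary codes.
\end{remark}

\subsection{Related works}

\paragraph{Constructions.}
The RLDC of~\cite{BGHSV06} has length $K^{1+O(1/q)}$, as Goldreich~\cite{Gol24} observed. For RLCCs, polynomial length was obtained in~\cite{GRR18}, length $K^{1+O(1/\sqrt q)}$ in~\cite{CGS20}, and length $K^{1+O(1/q)}$ in~\cite{AS21}. We follow the plan of the last two works: walk from the given coordinate to a random one, and certify each step with a PCP of proximity. The regime of constant rate is studied in~\cite{KM24,CY24}.

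The closest result is that of Gur, Minzer, Weissenberg and Zheng~\cite{GMWZ25}. They construct $3$-query RLDCs of length $\tilde O(K^2)$ over a constant alphabet. This is the RLDC case $L=1$ of Theorem~\ref{thm:main}, with a better lower-order factor. From them we take the idea of using two-query decodable PCPs, a notion due to~\cite{MR10,DH13}. We build our own such proof system, because an RLCC must also correct the symbols of its proofs. Its algebraic ingredients come from~\cite{BFL91,ALMSS98}.

\paragraph{Lower bounds.}
Lower bounds for RLDCs sample the rarely queried coordinates, as in~\cite{KT00}, and guess the frequently queried ones~\cite{GL21,DGL23}. The exponent $1+1/\lceil q/\sigma\rceil$ was proved in~\cite{GGS25} for non-adaptive decoders. For binary codes with adaptive decoders and two-sided error, \cite{GGS26} proves any exponent below $1+1/(2q)$. Theorem~\ref{thm:large}(b) is a small sharpening of~\cite{GGS25} and uses the same method. Part (c) needs an additional shortening argument, in the spirit of the bounds for locally correctable codes in~\cite{DK11,BGT17}.

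The proof of Theorem~\ref{thm:cond} obtains an LDC from a shattered family of smooth functions, an idea of Bri\"et, Dvir and Gopi~\cite{BDG19}. Other reductions from RLDCs to LDCs~\cite{GKMM25,CLM26} apply when the error is below a threshold that depends on the alphabet. Ours applies when the code is too short.

\subsection{Organization}
Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} fixes notation and states the results we use. Section~\ref{sec:walk} describes the random walk and proves Theorem~\ref{thm:large}(a). Section~\ref{sec:pcpp} constructs the proof system. Section~\ref{sec:comp} combines the two and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:sigma}. The lower bounds are in Section~\ref{sec:lower}.

\section{Proof overview}\label{sec:overview}

\subsection{The walk}
We encode the message as a polynomial $F$ over a field of size $K^{o(1)}$, with $K^{1+o(1)}$ points in its domain. We split the variables into $L$ blocks. Step $j$ of the walk moves along a random line whose direction lies in block $j$, so after $L$ steps the position is uniform. There are only $K^{1+1/L+o(1)}$ such lines.

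If the restriction of $F$ to each line is stored as one symbol, then a step costs one query. A false claim about the current point forces a false polynomial on the line, and hence a false claim about the next point. The last claim is compared with the table of $F$ at a uniformly random position.

\subsection{Proofs of proximity and composition}
To reach a constant alphabet, we replace each line by a proof. Two queries to this proof return a claim about the point where the walk enters the line and a claim about the point where it leaves. Except with small probability, the first claim cannot be false while the second is true. The lines are so short that the proofs may have quasi-polynomial length.

The proof symbols must be correctable too. The natural proof about a symbol uses larger symbols, which would need still larger ones. We end this regress as follows. Every proof symbol depends on at most $J$ curves of an auxiliary polynomial. A claim about $J-1$ curves can be verified with symbols that depend on those curves and one more. To correct a symbol, we ignore one of its $J$ curves at random and verify a random linear combination of the rest. The omission adds only $1/J$ to the error.

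\subsection{Lower bounds}
Say that a coordinate has \emph{level} $\theta$ if the decoder queries it with probability $N^{-\theta}$. An adversary can overwrite all coordinates below any level $\theta<1$, so the decoder must guard the whole range of levels. In a code of rate $N^{-\gamma}$, one query can guard an interval of length about $\gamma$. This gives Theorem~\ref{thm:large}(b).

Over a constant alphabet, a window of levels of length $\gamma$ needs two queries. If it contains only one, the adversary's best answer to that query can be estimated from constantly many coordinates above the window. The resulting statistics distinguish all pairs of codewords. Many of them can therefore be prescribed independently, and this yields an LDC of polynomial length.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. Asymptotic notation refers to $K\to\infty$, with the query complexity, radius and soundness fixed.

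\subsection{Relaxed decoders}
\begin{definition}
Let $C\subseteq\Sigma^N$, and let $\tau$ be a function on $C$, called a \emph{target}. A \emph{relaxed decoder} for $\tau$ with radius $\delta$ and soundness $\sigma$ is a randomized oracle algorithm with the following properties for all $c\in C$. On $c$ it always outputs $\tau(c)$. On any word that differs from $c$ in at most $\delta N$ positions, it outputs $\tau(c)$ or $\bot$ with probability at least $\sigma$.
\end{definition}
The targets of an RLDC are the message bits, and those of an RLCC are the codeword symbols.

\subsection{Reed--Muller codes}\label{sec:rm}
Fix $L$ and a prime $p>8$. Let $Q$ be the least power of $p$ that is at least $2^{(\log\log K)^2}$, and let $\F=\F_Q$. Write $\F^\times$ for its nonzero elements and $\Fd$ for the set of $\F_p$-linear maps $\F\to\F_p$. Put
\[
m=\lfloor\log(Q/p)\rfloor,\qquad d=2^m-1 .
\]
Two distinct univariate polynomials of degree at most $d$ agree at a uniform $t\in\F^\times$ with probability at most $d/(Q-1)\le1/p$. Two distinct elements of $\F$ agree under a uniform $\lambda\in\Fd$ with probability $1/p$.

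Let $M$ be the least multiple of $L$ with $(d/M)^M\ge K$. We have $d=\Theta(Q)$, and $d/M=Q^{1-o(1)}$ whenever $M\le\log K$. It follows that
\[
Q^M=K^{1+o(1)} .
\]
The polynomials $\F^M\to\F$ of total degree at most $d$ form a space of dimension $\binom{M+d}{M}\ge K$. Choose $K$ pairs $(x,\lambda)\in\F^M\times\Fd$ for which the functionals $F\mapsto\lambda(F(x))$ are linearly independent. We encode the message $\F_p$-linearly as a polynomial $F$ on which these functionals equal the message bits.

\subsection{Tools}
We use Hoeffding's and Chernoff's bounds, which also hold for sampling without replacement~\cite{Hoe63}, and the following results.

\begin{theorem}[Linearity test~\cite{BLR93}]\label{thm:blr}
If a function $f$ from a finite $\F_p$-vector space to $\F_p$ has relative distance $\Delta$ from the linear functions, then $\Pr_{\psi,\psi'}[f(\psi)+f(\psi')\ne f(\psi+\psi')]\ge\Delta/6$.
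\end{theorem}

\begin{theorem}[Low-degree test~\cite{FS95}]\label{thm:ldt}
There is a constant $c$ such that the following holds when $|\F|\ge cD$. Let $g\colon\F^m\to\F$, and let $g_{a,b}$, for $a,b\in\F^m$, be univariate polynomials of degree at most $D$. If $\Pr_{a,b,t}[g_{a,b}(t)\ne g(a+tb)]\le\eta\le1/16$, then $g$ is $2\eta$-close to a polynomial of total degree at most $D$.
\end{theorem}

A two-player game is a \emph{projection game} if, for each pair of questions and each answer of Alice, at most one answer of Bob wins.

\begin{theorem}[Parallel repetition~\cite{Rao11,DS14}]\label{thm:rep}
If a projection game has value at most $1-\eta$, then its $h$-fold parallel repetition has value at most $(1-\eta^2/16)^h$.
\end{theorem}

\begin{theorem}[Janson's inequality, see~\cite{JLR00}]\label{thm:janson}
Let $W$ be a random subset of a finite set, with elements included independently. Let $X=\sum_ia_i\mathbf 1[S_i\subseteq W]$ with $a_i\ge0$ and all $S_i$ nonempty. Then $\Pr[X=0]\le\exp(-(\E X)^2/2\Delta)$, where $\Delta=\sum_{i,j:\,S_i\cap S_j\ne\emptyset}a_ia_j\Pr[S_i\cup S_j\subseteq W]$.
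\end{theorem}
The weighted form follows from the usual one by repeating sets.

A family $\mathcal F$ of functions $\Omega\to[0,1]$ \emph{$\alpha$-shatters} a set $V\subseteq\Omega$ if there are thresholds $\vartheta_G\in[0,1]$, for $G\in V$, with the following property. For each choice of signs $(s_G)_{G\in V}$, some $f\in\mathcal F$ satisfies $s_G(f(G)-\vartheta_G)\ge\alpha$ for all $G\in V$.

\begin{theorem}[{Rudelson and Vershynin~\cite[Theorem 4.4]{RV06}}]\label{thm:rv}
For all $\alpha,\xi\in(0,1)$ there are constants $A,\alpha'>0$ such that the following holds for every finite $\Omega$. If $\mathcal F$ does not $\alpha'$-shatter any set of size greater than $v$, then $\mathcal F$ is covered by $\exp\big(A(v+1)(\log2|\Omega|)^{1+\xi}\big)$ balls of radius $\alpha/3$ in the supremum norm.
\end{theorem}

\section{A random walk on the Reed--Muller code}\label{sec:walk}

Write $\F^M=U_1\oplus\dots\oplus U_L$, where each $U_j$ is spanned by $M/L$ coordinate vectors. A \emph{stored line} is a pair $(x,u)$ with $x\in\F^M$ and $u\in U_1\cup\dots\cup U_L$. Its polynomial is $t\mapsto F(x+tu)$. The number of stored lines is at most
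\[
L\,Q^{M+M/L}=K^{1+1/L+o(1)} .
\]
The walk from a point $x_0$ is defined by
\begin{equation}\label{eq:walk}
x_j=x_{j-1}+t_ju_j\qquad(1\le j\le L),
\end{equation}
where $u_j\in U_j$ and $t_j\in\F^\times$ are uniform and independent. Its endpoint $x_L$ is uniform in $\F^M$.

\begin{proof}[Proof of Theorem~\ref{thm:large}(a)]
The alphabet consists of the univariate polynomials of degree at most $d$, so a symbol has $K^{o(1)}$ bits. The codeword contains the polynomial of each stored line. It also contains the least number of copies of the table of $F$ that fill at least half of the codeword. Its length is $K^{1+1/L+o(1)}$.

To decode $F(x_0)$, sample the walk~\eqref{eq:walk} and read the symbol $y_j$ of each line $(x_{j-1},u_j)$. Check that $y_j(t_j)=y_{j+1}(0)$ for $j<L$. Check also that $y_L(t_L)$ equals the value at $x_L$ in a random copy of the table. Output $y_1(0)$ if all checks pass, and $\bot$ otherwise. This takes $L+1$ queries and is always correct on a codeword.

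Suppose the word is $\delta$-close to the encoding of $F$. The last symbol read is corrupted with probability at most $2\delta$. If it is intact and the decoder outputs a wrong value, then for some $j$ we have $y_j(0)\ne F(x_{j-1})$ and $y_j(t_j)=F(x_j)$. For each $j$ this has probability at most $1/p$, since $t_j$ is independent of the line. The error is thus at most $L/p+2\delta$. This handles the message bits and the table symbols.

To correct the symbol $y$ of a line $(x,u)$, read it, choose $t\in\F^\times$ uniformly, and decode $F(x+tu)$ as above. Output $y$ if the result is $y(t)$, and $\bot$ otherwise. This takes $L+2$ queries and has error at most $(L+1)/p+2\delta$. Now take $p$ large and $\delta=\eps/4$, with $L=q-1$ for RLDCs and $L=q-2$ for RLCCs.
\end{proof}

\section{PCPs of proximity}\label{sec:pcpp}

This section deals with a single line. Let $\kappa(t)=(t,t^2,t^4,\dots,t^{2^{m-1}})$. Every univariate polynomial of degree at most $d=2^m-1$ equals $Y\circ\kappa$ for a unique multilinear $Y\colon\F^m\to\F$, which we call its \emph{lift}.

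Fix a constant $J\ge2$ and a degree bound $e$ with $2m\le e=O(m^2)$. We choose $e$ in Section~\ref{sec:admissible}, and no constant below depends on it. A \emph{curve} is a polynomial map $\Gamma\colon\F\to\F^m$ of degree at most $e$. Points are curves of degree zero. Let $P_\Gamma$ be the space of univariate polynomials of degree at most $m\deg\Gamma$, so that $Y\circ\Gamma\in P_\Gamma$.

\begin{definition}
An \emph{entry} is a pair $z=(\Gamma,\varphi)$, where $\Gamma$ is a curve and $\varphi\colon P_\Gamma\to\F_p$ is $\F_p$-linear. Its value on $Y$ is $z(Y)=\varphi(Y\circ\Gamma)$. A \emph{table} assigns an element of $\F_p$ to every entry, and the \emph{honest table} of $Y$ is $z\mapsto z(Y)$. A \emph{form} $\chi$ is a formal sum of $J-1$ entries, and $\chi(Y)$ is the sum of their values.
\end{definition}
A single entry is regarded as a form by adding entries with $\varphi=0$.

\subsection{A test with constantly many queries}

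\begin{lemma}\label{lem:test}
There are constants $R,A\ge1$, depending only on $J$, such that the following holds for all large $K$. Every form $\chi$ has a non-adaptive test that reads $R$ entries of a table. Each of these entries is on a curve of $\chi$ or on a curve of degree at most $2m$. The random choices of the test include a uniform pair $(t,\lambda)\in\F^\times\times\Fd$. The test either rejects or outputs a pair $(\vin,\vout)$, and it has two properties.
\begin{enumerate}
\item On the honest table of a multilinear $Y$, it always outputs $\big(\chi(Y),\lambda(Y(\kappa(t)))\big)$.
\item If it rejects a table $f$ with probability at most $\eta$, then there is a multilinear $Y'$ such that, on $f$, it outputs $\big(\chi(Y'),\lambda(Y'(\kappa(t)))\big)$ with probability at least $1-A\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each curve $\Gamma$, let $g_\Gamma\in P_\Gamma$ be such that $\varphi\mapsto\varphi(g_\Gamma)$ is closest to $f(\Gamma,\cdot)$, and let $\Delta_\Gamma$ be the distance. The curves of degree zero give a function $g\colon\F^m\to\F$.

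To \emph{read} $\varphi(g_\Gamma)$, choose uniform $\psi,\psi'$. Reject unless $f(\Gamma,\psi)+f(\Gamma,\psi')=f(\Gamma,\psi+\psi')$, and return $f(\Gamma,\varphi+\psi)-f(\Gamma,\psi)$. The result differs from $\varphi(g_\Gamma)$ with probability at most $2\Delta_\Gamma$. To \emph{compare} two elements of $\F$, read their images under a fresh uniform element of $\Fd$ and reject if these differ. We use two subroutines.
\begin{itemize}
\item \emph{Evaluate $\mu\in\Fd$ at $x$.} Choose a line $\ell(s)=x+sb$ with $b$ uniform, and a uniform $s\in\F^\times$. Compare $g_\ell(s)$ with $g(\ell(s))$. Read and return $\mu(g_\ell(0))$.
\item \emph{Certify $\Gamma$.} Choose uniform $s\in\F$ and $\mu\in\Fd$. Read $\mu(g_\Gamma(s))$, and reject unless it equals the result of evaluating $\mu$ at $\Gamma(s)$.
\end{itemize}
The test has four steps.
\begin{enumerate}
\item Choose a uniform line $\ell(s)=a+sb$ and a uniform $s\in\F$. Compare $g_\ell(s)$ with $g(\ell(s))$.
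\item Choose uniform $x\in\F^m$ and $\omega\in\F$. Let $e_1,\dots,e_m$ be the unit vectors, and let $s_0,\dots,s_{2m}\in\F$ be fixed distinct elements. Let $\Gamma$ be the curve of degree at most $2m$ with $\Gamma(s_0)=x$, $\Gamma(s_j)=x+e_j$ and $\Gamma(s_{m+j})=x+\omega e_j$ for $1\le j\le m$. Certify $\Gamma$. Choose uniform $\mu_1,\dots,\mu_m\in\Fd$, read the single functional
\[
\sum_{j=1}^m\mu_j\big(g_\Gamma(s_{m+j})-(1-\omega)g_\Gamma(s_0)-\omega g_\Gamma(s_j)\big),
\]
and reject unless it is zero.
\item For each entry $(\Gamma_j,\varphi_j)$ of $\chi$, certify $\Gamma_j$ and read $\varphi_j(g_{\Gamma_j})$. Let $\vin$ be the sum of the results.
\item Let $\vout$ be the result of evaluating $\lambda$ at $\kappa(t)$.
\end{enumerate}
The test reads $O(J)$ entries, and we pad this number to exactly $R$. Property 1 is immediate.

For property 2 we may assume that $\eta$ is small in terms of $J$, by taking $A$ large. Consider the \emph{ideal run}, which uses the same random choices but in which every read returns the true value $\varphi(g_\Gamma)$. By Theorem~\ref{thm:blr}, each actual read is incorrect with probability at most $12\eta$. So the ideal run differs from the actual one with probability at most $12R\eta$. Hence each check of the ideal run fails with probability at most $\eta'=(12R+1)\eta$.

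A comparison of distinct elements fails with probability at least $1/2$. By step 1 and Theorem~\ref{thm:ldt}, $g$ is therefore $4\eta'$-close to a polynomial $Y'$ of total degree at most $m$.

In any one evaluation, the point $\ell(s)$ is uniform, so $g_\ell(s)\ne Y'(\ell(s))$ with probability at most $6\eta'$. Distinct polynomials of degree at most $m$ differ on at least half of $\F^\times$. Thus $g_\ell=Y'\circ\ell$ except with probability $12\eta'$, and in that case the evaluation returns $\mu(Y'(x))$.

In any one certification, it follows that $\mu(g_\Gamma(s))\ne\mu(Y'(\Gamma(s)))$ with probability at most $13\eta'$. Since $em\le Q/2$, we get $g_\Gamma=Y'\circ\Gamma$ except with probability $52\eta'$. The curves of $\chi$ are not random, so $g_{\Gamma_j}=Y'\circ\Gamma_j$ for all of them.

Suppose that $Y'$ has degree at least two in its $j$th variable. Then
\[
Y'(x+\omega e_j)-(1-\omega)Y'(x)-\omega Y'(x+e_j)
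\]
is a nonzero polynomial in $(x,\omega)$ of degree at most $m+1$. It is nonzero at a random point with probability at least $1/2$. So the last check of step 2 fails with probability at least $1/4-52\eta'>\eta'$, a contradiction. Hence $Y'$ is multilinear.

The ideal run therefore computes $\vin=\chi(Y')$, and it computes $\vout=\lambda(Y'(\kappa(t)))$ except with probability $12\eta'$. The actual run accepts and coincides with it except with probability $\eta'$.
\end{proof}

\subsection{Reducing to two queries}

Let $n_1,n_2$ be constants to be chosen, and put $r=n_1n_2R$. A \emph{proof} $\Pi$ assigns to each set $S$ of at most $r$ entries a function $\Pi(S)\colon S\to\F_p$. The honest proof of $Y$ consists of the restrictions of its honest table. The procedure $\Check^\Pi(\chi)$ is as follows.
\begin{enumerate}
\item Sample $n_1n_2$ independent copies of the test for $\chi$, arranged in $n_1$ groups of size $n_2$. Let $S_a$ be the set of all entries they read.
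\item From each group choose one of its $n_2R$ queries uniformly. Let $S_b$ be the set of chosen entries.
\item Query $a=\Pi(S_a)$ and $b=\Pi(S_b)$. Reject unless $a$ extends $b$, every copy accepts $a$, and all copies output the same $\vin$.
\item Choose a uniform copy and return its values $(\vin,\vout,t,\lambda)$.
\end{enumerate}
The pair $(t,\lambda)$ is uniform. It is determined by the random choices alone, as are both queries.

\begin{lemma}\label{lem:two}
Let $\eps_1\in(0,1)$ and $p\ge8/\eps_1$. There are constants $n_1,n_2$, depending only on $\eps_1$ and $J$, such that for every multilinear $Y$, every form $\chi$ and every proof $\Pi$,
\[
\Pr\big[\Check^\Pi(\chi)\text{ accepts},\ \vin\ne\chi(Y),\ \vout=\lambda(Y(\kappa(t)))\big]\le4\eps_1 .
\]
\end{lemma}

\begin{proof}
Call a copy \emph{truthful} if it accepts and its $\vout$ equals $\lambda(Y(\kappa(t)))$ for its own pair $(t,\lambda)$.

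Consider the following projection game. Alice receives the random choices of $n_2$ copies of the test, and answers with values for all entries they read. Bob receives the entry of a uniformly chosen one of the $n_2R$ queries, and answers with its value. They win if their answers agree, every copy accepts Alice's values with $\vin\ne\chi(Y)$, and at least $\eps_1n_2$ copies are truthful on her values.

Put $\eta=\eps_1/(4A)$. We claim that the value of the game is at most $1-\eta/R$, for every $n_2$. A strategy for Bob is a table $f$. Each copy in which Alice departs from $f$ contributes at least $1/(n_2R)$ to the probability that the answers disagree. So it suffices to show that her conditions force her to depart from $f$ in an expected fraction at least $\eta$ of the copies. (An answer that violates her conditions loses outright.)

This is clear if the test rejects $f$ with probability more than $\eta$. Otherwise, let $Y'$ be as in Lemma~\ref{lem:test}. If $Y'=Y$, then a copy run on $f$ outputs $\vin=\chi(Y)$ with probability at least $3/4$, and Alice must depart from $f$ in each such copy. If $Y'\ne Y$, then $Y'\circ\kappa\ne Y\circ\kappa$. A copy run on $f$ is then truthful with probability at most $A\eta+2/p\le\eps_1/2$. Alice needs a fraction $\eps_1$ of truthful copies, so she departs from $f$ in an expected fraction at least $\eps_1/2$. This proves the claim.

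Choose $n_1$ so that $(1-\eta^2/(16R^2))^{n_1}\le\eps_1$, and then $n_2$ so that $n_1\exp(-2\eps_1^2n_2)\le\eps_1$. We split the event in the lemma into three cases, according to which copies are truthful on $a$.
\begin{itemize}
\item Less than a $2\eps_1$ fraction of all copies are truthful. Then the returned copy is truthful with probability at most $2\eps_1$.
\item At least a $2\eps_1$ fraction are truthful, but some group has fewer than $\eps_1n_2$ truthful copies. Permuting the copies does not change $S_a$, and hence does not change $a$. So, given the multiset of copies, the groups form a uniformly random partition of it. By Hoeffding's bound, this case has probability at most $\eps_1$.
\item Every group has at least $\eps_1n_2$ truthful copies. If the procedure accepts with $\vin\ne\chi(Y)$, then players who answer with $\Pi(S_a)$ and $\Pi(S_b)$ win the $n_1$-fold repeated game. By Theorem~\ref{thm:rep}, this has probability at most $\eps_1$.\qedhere
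\end{itemize}
\end{proof}

\subsection{Admissible sets}\label{sec:admissible}

Set $e=r(2m^2+1)$.

\begin{definition}
A set $S$ of at most $r$ entries is \emph{admissible} if it has a partition $S_1,\dots,S_J$ and there are curves $\Gamma_1,\dots,\Gamma_J$ with the following property. For each $z\in S_j$ there is an $\F_p$-linear $\varphi_z$ such that $z(Y)=\varphi_z(Y\circ\Gamma_j)$ for all multilinear $Y$.
\end{definition}

\begin{lemma}\label{lem:admissible}
For every form $\chi$, the procedure $\Check(\chi)$ queries only admissible sets. The number of admissible sets is $K^{o(1)}$.
\end{lemma}

\begin{proof}
The entries on the curves of $\chi$ make up $J-1$ parts. Every other entry is on a curve of degree at most $2m$. By interpolation, its value is a linear function of the values of $Y$ at $2m^2+1$ points. There are at most $e$ such points in total, and a single curve of degree at most $e$ passes through all of them. So the other entries make up one more part.

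There are at most $Q^{m(e+1)}Q^{em+1}=2^{O(m^4)}$ entries. The count follows because $r$ is constant and $m=O((\log\log K)^2)$.
\end{proof}

\section{Composition and the local correcting algorithm}\label{sec:comp}

We now prove Theorem~\ref{thm:main}. Put $\eps_1=\eps/(8L+12)$, $\delta=\eps/4$ and $J=\lceil1/\eps_1\rceil$. Fix a prime $p\ge8/\eps_1$, and take the constants of Section~\ref{sec:pcpp}.

\subsection{Constructing the composed code}

The alphabet is $\Sigma=\F_p^r$. Shorter symbols are padded with zeros, and the algorithms treat the padding as zero whatever it contains. Let $F$ be the polynomial of the message. The codeword has two parts.
\begin{enumerate}
\item The \emph{proof part} has a symbol for each stored line $\ell$ and each admissible set $S$. This symbol is $(z(Y_\ell))_{z\in S}$, where $Y_\ell$ is the lift of the polynomial of $\ell$.
\item The \emph{Reed--Muller part} consists of copies of the table $(\lambda(F(x)))_{x\in\F^M,\lambda\in\Fd}$. We take the least number of copies that fill at least half of the codeword.
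\end{enumerate}
By Lemma~\ref{lem:admissible}, the length is $K^{1+1/L+o(1)}$. The relative distance is at least $\frac12(1-1/p)^2\ge1/3$.

The algorithms below are plainly correct on codewords. For their soundness, fix a word that is $\delta$-close to the encoding of $F$.

\subsection{Local correction algorithm for the Reed--Muller part}

The procedure $\Walk(x_0,\lambda_0)$ decodes $\lambda_0(F(x_0))$.
\begin{enumerate}
\item For $j=1,\dots,L$, choose a uniform $u_j\in U_j$. Run $\Check$ on the symbols of the line $(x_{j-1},u_j)$, taking as the form the entry $(0,\lambda_{j-1})$ on the constant curve $0$. Call the result $(\vin^j,\vout^j,t_j,\lambda_j)$, and put $x_j=x_{j-1}+t_ju_j$.
\item Read position $(x_L,\lambda_L)$ in a random copy of the table.
\item Output $\bot$ if some $\Check$ rejects, if $\vout^j\ne\vin^{j+1}$ for some $j<L$, or if $\vout^L$ differs from the table value. Otherwise output $\vin^1$.
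\end{enumerate}

\begin{lemma}\label{lem:walk}
$\Walk$ makes $2L+1$ non-adaptive queries. It outputs a value other than $\lambda_0(F(x_0))$ and $\bot$ with probability at most $4L\eps_1+2\delta$.
\end{lemma}

\begin{proof}
Let $Y$ be the lift for the line of step $j$. Since $\kappa(0)=0$, the form of that step has value $\lambda_{j-1}(F(x_{j-1}))$ on $Y$. Also $\lambda_j(Y(\kappa(t_j)))=\lambda_j(F(x_j))$.

The pair $(x_L,\lambda_L)$ is uniform, so the table value is corrupted with probability at most $2\delta$. If it is intact and the output is wrong, then at some step $j$ the procedure $\Check$ accepts with $\vin^j$ wrong and $\vout^j$ right. Condition on the earlier steps and on $u_j$. Lemma~\ref{lem:two} then bounds the probability of this event by $4\eps_1$.
\end{proof}

Each message bit has the form $\lambda(F(x))$, so this proves the RLDC assertion. To correct a symbol of the Reed--Muller part, read it and run $\Walk$ from its position. Output the symbol if $\Walk$ returns the same value, and $\bot$ otherwise.

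\subsection{Local correction algorithm for the proof part}

Consider the position of a line $\ell=(x,u)$ and an admissible set $S$. Fix parts $S_j$, curves $\Gamma_j$ and functionals $\varphi_z$ that witness admissibility.
\begin{enumerate}
\item Read the symbol $s\colon S\to\F_p$.
\item Choose a uniform $j_0\in\{1,\dots,J\}$ and independent uniform $\alpha_z\in\F_p$ for $z\in S\setminus S_{j_0}$. Define a form and a claimed value by
\[
\chi=\sum_{j\ne j_0}\Big(\Gamma_j,\sum_{z\in S_j}\alpha_z\varphi_z\Big),\qquad v=\sum_{z\in S\setminus S_{j_0}}\alpha_zs(z).
\]
\item Run $\Check(\chi)$ on the symbols of $\ell$, obtaining $(\vin,\vout,t,\lambda)$. Then run $\Walk(x+tu,\lambda)$.
\item Output $s$ if $\Check$ accepts, $\vin=v$, and $\Walk$ returns $\vout$. Otherwise output $\bot$.
\end{enumerate}

\paragraph{Query complexity.}
The algorithm makes $1+2+(2L+1)=2L+4$ non-adaptive queries. All the queried positions exist, by Lemma~\ref{lem:admissible}.

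\paragraph{Proof of correctness.}
If $s$ is correct, the output is $s$ or $\bot$. Suppose instead that $s(z)\ne z(Y_\ell)$ for some $z\in S$. With probability $1-1/J$ this entry is outside $S_{j_0}$, and in that case $v=\chi(Y_\ell)$ with probability $1/p$. If $v\ne\chi(Y_\ell)$ and the algorithm outputs $s$, then either the event of Lemma~\ref{lem:two} occurs or $\Walk$ outputs a wrong value. The error is therefore at most
\[
\frac1J+\frac1p+4\eps_1+4L\eps_1+2\delta\le(4L+6)\eps_1+2\delta=\eps .
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:sigma}]
Let $L=\lceil(q-3)/(2\sigma)\rceil-3$. Then $L>(q-9)/(2\sigma)$, so the code of Theorem~\ref{thm:main} is short enough. Also $\sigma<(q-3)/(2L+4)$. Choose $\eps\le1-\sigma$ so small that $(1-\eps)(q-3)/(2L+4)\ge\sigma$.

List the queries of the correcting algorithm in order: the symbol being corrected, the pair $a,b$ of each $\Check$, and the table value. Every reason for aborting depends only on symbols within three consecutive places of this list.

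If the list has length at most $q$, run the whole algorithm. Otherwise, choose a uniformly random cyclic interval of $q-1$ places. Read these and the first symbol, and perform the checks whose symbols have been read. Output the first symbol unless one of these checks fails.

If the first symbol is wrong, some check of the full algorithm fails with probability at least $1-\eps$. The interval is independent of the other random choices, so it includes that check with probability at least $(q-3)/(2L+4)$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $C\subseteq\Sigma^N$, $K=\log|C|$, and $N$ is large. We treat RLDCs and RLCCs together. In both cases there are at most $N^2$ targets, and any two codewords differ on some target.

\subsection{Large alphabets}

Here the decoders are non-adaptive and $\log|\Sigma|=N^{o(1)}$. Lemmas~\ref{lem:sample} and~\ref{lem:easy} follow the method of~\cite{GGS25}.

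\begin{lemma}\label{lem:sample}
Let $S$ be a random set of size at most $q$, and let $E$ be an event of probability at least $\beta$. Let $W$ contain each element $u$ independently with probability $\rho_u$. Suppose that
\[
\Pr[T\subseteq S]\le\nu\prod_{u\in T}\rho_u
\]
whenever $T$ is a nonempty subset of a value that $S$ takes on $E$. Then $W$ contains one of these values, except with probability $\exp(-\beta^2/(2^{q+1}\nu))$.
\end{lemma}

\begin{proof}
We may assume that $S$ is nonempty on $E$. Write $\rho(T)=\prod_{u\in T}\rho_u$. Apply Theorem~\ref{thm:janson}, giving each outcome $\omega\in E$ the weight $\Pr[\omega]/\rho(S_\omega)$. Then $\E X\ge\beta$, and
\[
\Delta\le\sum_{\omega\in E}\Pr[\omega]\sum_{\emptyset\ne T\subseteq S_\omega}\frac{\Pr[T\subseteq S]}{\rho(T)}\le2^q\nu.\qedhere
\]
\end{proof}

Fix a large integer $B$, let $\Theta=\{0,1/B,\dots,1-1/B\}$, and fix a positive $\gamma\in\Theta$. For a given target, let $S$ be the random query set of its decoder, and put $\lev(u)=-\log_N\Pr[u\in S]$. Call $S$ \emph{$\theta$-bad} if, for some $t\ge1$, at least $t$ of its elements have level in $[\theta,\theta+t\gamma)$. Otherwise call it \emph{$\theta$-good}.

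For every $\theta_0\in\Theta$,
\begin{equation}\label{eq:count}
\big|\{\theta\in\Theta:\theta\ge\theta_0,\ S\text{ is $\theta$-bad}\}\big|\le\gamma B\cdot\big|\{u\in S:\lev(u)\ge\theta_0\}\big| .
\end{equation}
To see this, take the least bad $\theta\ge\theta_0$ and a corresponding $t$. The interval $[\theta,\theta+t\gamma)$ contains at most $t\gamma B$ points of $\Theta$ and the levels of at least $t$ elements of $S$. Remove it and repeat.

Fix a constant $\beta>0$. Call a target \emph{easy} if, for some $\theta\in\Theta$, the set $S$ is $\theta$-good with probability at least $1-\sigma+\beta$. Let $W$ contain each coordinate independently with probability $\rho=N^{-\gamma+1/B}$.

\begin{lemma}\label{lem:easy}
Fix $c\in C$. With probability $1-o(1)$, uniformly in $c$, every codeword that agrees with $c$ on $W$ also agrees with $c$ on all easy targets.
\end{lemma}

\begin{proof}
Fix an easy target $\tau$ and its $\theta$. Let $H=\{u:\lev(u)<\theta\}$, so that $|H|\le qN^\theta\le\delta N$. Fix a value $b\ne\tau(c)$ and a string $z\in\Sigma^H$, and let $w$ equal $z$ on $H$ and $c$ elsewhere. Let $E$ be the event that $S$ is $\theta$-good and the decoder does not output $b$ on $w$. By soundness, $\Pr[E]\ge\beta$.

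On $E$, every $t$-element subset $T$ of $S\setminus H$ has an element of level at least $\theta+t\gamma$. Hence
\[
\Pr[T\subseteq S]\le N^{-\theta-t\gamma}\le N^{-\theta-1/B}\rho^t .
\]
By Lemma~\ref{lem:sample}, $W$ contains $S\setminus H$ for some outcome in $E$, except with probability $\exp(-\Omega(N^{\theta+1/B}))$. There are $\exp(N^{\theta+o(1)})$ pairs $(b,z)$ and at most $N^2$ targets. So with probability $1-o(1)$ this holds for all of them at once.

Now suppose that a codeword $c'$ agrees with $c$ on $W$ and that $b=\tau(c')\ne\tau(c)$. Take $z=c'|_H$. On the outcome found above, the decoder has the same view of $w$ as of $c'$. By completeness it outputs $b$, which contradicts the definition of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}(b)]
Take $\gamma<\sigma/q$ and $\beta=\sigma-q\gamma$. By~\eqref{eq:count}, each query set is bad for at most a $q\gamma$ fraction of $\Theta$. So every target is easy. By Lemma~\ref{lem:easy}, there is a set $W$ of size at most $2\rho N$ such that at least half of the codewords are determined by their restriction to $W$. Therefore $K\le N^{1-\gamma+1/B+o(1)}$. Letting $B$ grow and $\gamma$ approach $\sigma/q$ gives $K\le N^{1-\sigma/q+o(1)}$, which is the stated bound.
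\end{proof}

For part (c), let $\gamma$ be the largest element of $\Theta$ for which $\eta=1-(q-1)\gamma$ is at least $4/B$. Then $1/(q-1)-3/B\le\gamma<1/2$. Put $\beta=1/(4B)$.

\begin{lemma}[Shortening]\label{lem:short}
Let $C$ be a non-adaptive $q$-query RLCC with radius $\delta$ and error at most $\beta$. Then there is such an RLCC $C'$ over the same alphabet, with radius $\delta/4$, length at most $N^{1-1/B}$, and $\log|C'|\ge K-N^{1-\gamma+1/B+o(1)}$.
\end{lemma}

\begin{proof}
Consider a coordinate that is not easy. For each $\theta$, its query set is $\theta$-good with probability less than $1/(2B)$. So the event $E$ that $S$ is $\theta$-bad for all $\theta\in\Theta$ has probability at least $1/2$.

On $E$, inequality~\eqref{eq:count} shows that at least $(1-\theta)/\gamma$ elements of $S$ have level at least $\theta$, for every $\theta\in\Theta$. Apply this with $\theta=1-(q-t)\gamma-1/B$ for $t=1,\dots,q$. We find that $S$ has $q$ elements $u_1,\dots,u_q$, listed in order of level, and that
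\[
\lev(u_t)\ge\eta+(t-1)\gamma-1/B .
\]

Let $D$ contain each coordinate with probability $\rho'=N^{-\eta+2/B}$, independently of $W$. We apply Lemma~\ref{lem:sample} to two disjoint copies of the coordinate set, sampled by $D$ and $W$ respectively. The lowest query is placed in the first copy and the others in the second. A subset whose last element is $u_t$ is contained in the query set with probability at most
\[
N^{-\lev(u_t)}\le N^{-1/B}\rho'\rho^{t-1},
\]
so we may take $\nu=N^{-1/B}$. Thus, with probability $1-o(1)$, every coordinate that is not easy has a query set with $u_1\in D$ and $u_2,\dots,u_q\in W$.

Fix $W$ and a nonempty $D$ with this property, such that $|W|\le2\rho N$, $|D|\le2\rho'N$, and the conclusion of Lemma~\ref{lem:easy} holds for at least half of the codewords. Among those codewords, keep the ones with the most common restriction to $W$. Call this subcode $C_0$. It satisfies $\log|C_0|\ge K-1-|W|\log|\Sigma|$.

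Every easy coordinate is constant on $C_0$. By completeness, every other coordinate is a function of a single coordinate in $D$. So for every coordinate $u$ there are $r(u)\in D$ and $\phi_u\colon\Sigma\to\Sigma$ with $c_u=\phi_u(c_{r(u)})$ for all $c\in C_0$.

Split each fiber of $r$ into as few pieces as possible of size at most $\lceil N/|D|\rceil$. There are at most $2|D|\le N^{1-1/B}$ pieces. The code $C'$ has one coordinate for each piece, holding the value $c_{r(u)}$ common to its elements $u$. The resulting map from $C_0$ to $C'$ is injective.

A word for $C'$ defines a word for $C$, by applying $\phi_u$ to the symbol of the piece that contains $u$. A $\delta/4$ fraction of errors in the former causes at most $(\delta/4)\cdot2|D|\cdot2N/|D|=\delta N$ errors in the latter. To correct a piece that holds $c_v$, simulate the decoder of coordinate $v$ on the latter word. Each simulated query costs one query.
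\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}(c)]
Suppose that the error is at most $1/(4B)$ and that $K\ge N^{1-\gamma+2/B}$. Apply Lemma~\ref{lem:short} repeatedly, as long as the current length is at least $N^{1-\gamma}$. Since $(1-1/B)^B<1/2<1-\gamma$, this stops after at most $B$ steps. The radius stays constant, and each step loses $o(K)$ bits.

The final code has length less than $N^{1-\gamma}$ and at least $2^{K/2}$ codewords. This is impossible, since $K/2>N^{1-\gamma}\log|\Sigma|$. Hence $K<N^{1-1/(q-1)+5/B}$, and it remains to take $B$ large in terms of $\zeta$.
\end{proof}

\subsection{Constant alphabets}

Now $\Sigma$ is fixed and the decoders may be adaptive. The decoder of a target is a distribution over decision trees, each with at most $Z=q|\Sigma|^q$ query nodes. Let $\pi(u)$ be the probability that coordinate $u$ appears anywhere in the tree. Then $\sum_u\pi(u)\le Z$.

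Fix $\gamma\in(0,1)$. For $\theta\in[0,1-\gamma)$, call $u$ \emph{heavy} if $\pi(u)>N^{-\theta}$, \emph{light} if $\pi(u)\le N^{-\theta-\gamma}$, and \emph{middle} otherwise. At most $ZN^\theta$ coordinates are heavy, and at most $ZN^{\theta+\gamma}\le\delta N$ are not light.

\begin{lemma}\label{lem:window}
Assume the LDC hypothesis. Fix a finite set $\Theta\subset[0,1-\gamma)$ and a constant $\beta\in(0,1)$. Suppose that for every codeword $c$ and every nonconstant target there is a $\theta\in\Theta$ such that, with probability at least $1-\sigma+\beta$, the decoder reads at most one middle coordinate when run on $c$. Then $K\le N^{1-\gamma+o(1)}$.
\end{lemma}

\begin{proof}
Suppose that $K\ge N^{1-\gamma+\zeta}$ for a constant $\zeta\in(0,1)$ and infinitely many codes in the family. We construct LDCs of polynomial length.

\paragraph{Separating the codewords.}
Fix a target $\tau$, a threshold $\theta$, a value $b$, and an assignment $z$ to the heavy coordinates. For a codeword $c$ and an assignment $y$ to the middle coordinates, let $(z,y,c)$ be the word that takes its light coordinates from $c$. Define
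\[
\Phi(c)=\max_y\Pr\big[\text{on $(z,y,c)$ the decoder reads at most one middle coordinate and outputs $b$}\big].
\]
Given distinct codewords $c$ and $c'$, choose $\tau$ with $\tau(c)\ne\tau(c')$. Choose $\theta$ for $c$ as in the statement, and let $b=\tau(c)$ and $z$ be the heavy part of $c$. Completeness gives $\Phi(c)\ge1-\sigma+\beta$. Soundness gives $\Phi(c')\le1-\sigma$.

\paragraph{Estimating $\Phi$ locally.}
Let $p_0$ be the probability of outputting $b$ without reading a middle coordinate. Let $p_{u,a}$ be the probability of outputting $b$ after reading $u$ and no other middle coordinate, when $y_u=a$. These probabilities do not depend on the rest of $y$, so
\[
\Phi(c)=p_0+\sum_{u\text{ middle}}\max_{a\in\Sigma}p_{u,a}.
\]
Fix an integer $s\ge(2Z|\Sigma|/\beta)^2$, and consider the following estimator.
\begin{itemize}
\item With probability $1/(Z+1)$, sample a tree and return the indicator of the event that defines $p_0$.
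\item For each middle $u$, with probability $\pi(u)/(Z+1)$, sample $s$ independent trees conditioned on containing $u$. Return the maximum over $a$ of the fraction of them in which the event that defines $p_{u,a}$ occurs.
\item With the remaining probability, return $0$.
\end{itemize}
Let $G(c)$ be its expectation. Each empirical fraction has standard deviation at most $1/\sqrt s$. Therefore
\[
\Phi(c)\le(Z+1)G(c)\le\Phi(c)+Z|\Sigma|/\sqrt s\le\Phi(c)+\beta/2 .
\]
The estimator needs only the light coordinates that appear in the sampled trees. It can read them non-adaptively, with at most $sZ$ queries. The probability $\pi_G(u')$ that it reads a given light coordinate $u'$ satisfies
\[
\pi_G(u')\le\frac{\pi(u')+s\sum_u\Pr[u\text{ and }u'\text{ are in the tree}]}{Z+1}\le s\,\pi(u')\le sN^{-\theta-\gamma}.
\]

\paragraph{Finding a shattered set.}
Let $\Omega_\theta$ be the collection of estimators with threshold $\theta$, so that $\log|\Omega_\theta|=O(N^\theta+\log N)$. View each codeword $c$ as the function $G\mapsto G(c)$ on $\Omega_\theta$. Any two codewords differ by at least $\alpha=\beta/(2Z+2)$ on some estimator. So if the code is covered by $n_\theta$ balls of radius $\alpha/3$ on each $\Omega_\theta$, then $|C|\le\prod_\theta n_\theta$. Hence for some $\theta$ every such cover has $\log n_\theta\ge K/|\Theta|$.

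Apply Theorem~\ref{thm:rv} with $\xi=\zeta/4$. It gives a constant $\alpha'>0$ and an $\alpha'$-shattered set $V\subseteq\Omega_\theta$ with
\[
|V|\ge N^{1-\gamma-\theta+\zeta/2}.
\]

\paragraph{Building the LDC.}
Let $\mu(u)$ be the average of $\pi_G(u)$ over $G\in V$, so that $\sum_u\mu(u)\le sZ$. Choose at random $k=\lceil N^{\zeta/3}\rceil$ disjoint groups in $V$, each of size $\lceil N^{1-\gamma-\theta}\log N\rceil$.

The numbers $\pi_G(u)N^{\theta+\gamma}/s$ lie in $[0,1]$. A sum of such samples exceeds any bound $X$ that is at least six times its mean with probability at most $2^{-X}$. So, for each group and each $u$, the average of $\pi_G(u)$ over the group is at most $6(\mu(u)+s/N)$, except with probability $N^{-6}$. Fix groups for which all these bounds hold.

To encode $x\in\{\pm1\}^k$, use shattering to choose a codeword $c$ with $x_j(G(c)-\vartheta_G)\ge\alpha'$ for every $j$ and every $G$ in group $j$. Repeat each coordinate $u$ of $c$ exactly $\lceil N\mu(u)+s\rceil$ times. The resulting length is $O(N)$.

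To decode $x_j$, choose a uniform $G$ in group $j$ and run its estimator on random copies of the coordinates. If the result is $X$, output $+1$ with probability $(1+X-\vartheta_G)/2$, and $-1$ otherwise. On an uncorrupted word this is correct with probability at least $1/2+\alpha'/2$. Each position is read with probability at most $6/N$. So a sufficiently small constant fraction of errors lowers the success probability by at most $\alpha'/4$.

Writing each symbol in binary changes the parameters by constant factors. We obtain binary constant-query LDCs of length $O(k^{3/\zeta})$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
For (a), take a multiple $\gamma$ of $1/B$ with $\gamma/(1-\gamma)<2\sigma/q$, and let $\Theta=\{0,1/B,\dots,1-\gamma-1/B\}$. Each coordinate is middle for at most $\gamma B$ of these $(1-\gamma)B$ thresholds. Thus, for every codeword and target, there is a $\theta$ for which the expected number of middle coordinates read is at most $q\gamma/(1-\gamma)$. The probability of reading two or more is then at most $q\gamma/(2(1-\gamma))<\sigma$. Lemma~\ref{lem:window} gives $N\ge K^{1+\gamma/(1-\gamma)-o(1)}$. Now let $\gamma/(1-\gamma)$ approach $2\sigma/q$.

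For (b), let $h=\lceil q/2\rceil$, take $\gamma<1/h$, and let $\Theta=\{0,\gamma,\dots,(h-1)\gamma\}$. The $h$ corresponding sets of middle coordinates are disjoint. They all lie in the set $H=\{u:\pi(u)>N^{-h\gamma}\}$, which has size at most $\delta N$.

Fix a codeword $c$ and a nonconstant target. Choose a codeword $c'$ on which the target has a different value, and consider the word that equals $c$ on $H$ and $c'$ elsewhere. Whenever the run on $c$ stays inside $H$, the decoder errs on this word. So the run on $c$ leaves $H$ with probability at least $\sigma$.

Such a run makes at most $q-1<2h$ queries in $H$, so it reads at most one coordinate from one of the $h$ middle sets. Therefore some $\theta\in\Theta$ has this property with probability at least $\sigma/h$. This exceeds $1-\sigma$, because $1-\sigma<1/(h+1)$. Lemma~\ref{lem:window} applies. Letting $\gamma$ approach $1/h$ gives $N\ge K^{h/(h-1)-o(1)}$.
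\end{proof}

\section{Concluding remarks and open problems}

In the walk underlying our codes, a step costs one query when a symbol can hold a line, and two queries over a constant alphabet. Theorem~\ref{thm:large} shows that the first cost is optimal for non-adaptive decoders. Theorem~\ref{thm:cond} shows that the second is optimal unless LDCs of polynomial length exist. Several questions remain.
\begin{enumerate}
\item Over a constant alphabet and with small error, our RLCC attains the exponent $1+1/L$ with $2L+4$ queries, while Theorem~\ref{thm:cond} requires only $2L+1$. Theorem~\ref{thm:large} shows that, for large symbols, correcting costs exactly one query more than decoding. What is the extra cost over a constant alphabet?
\item What is the optimal constant in the exponent for binary codes?
\item Can Theorem~\ref{thm:cond} be proved without the LDC hypothesis, at least for three queries?
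\item Do the lower bounds of Theorem~\ref{thm:large} hold for adaptive decoders?
\end{enumerate}

\end{document}
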